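\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\ev}{\mathrm{ev}}

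\title{Complex $K$-theory, Hamiltonian fibrations and the Brauer group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P\to B$ be a Hamiltonian fibration with closed fibre $X$ over a finite complex. We prove that the complex $K$-theory of $P$ is additively that of $B\times X$ whenever $H^3(B;\bZ)$ is torsion-free, and that this condition characterises the bases over which all Hamiltonian fibrations split in $K$-theory. The base may have any dimension, any fundamental group, and any torsion in higher degrees. Over an arbitrary base the splitting holds after inverting the order of the Brauer group. The corresponding statements for integral cohomology and complex cobordism are false, even over $3$-connected bases. The proof applies the virtual classes of Abouzaid, McLean and Smith to families of chains of spheres. It also uses a new result in homotopy theory: in circle-equivariant mod $p$ $K$-theory, the free loop space of a $2$-connected space becomes almost contractible in the limit over iterated $p$-fold covers of loops.
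\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(X,\omega)$ be a closed connected symplectic manifold. A \emph{Hamiltonian fibration} with fibre $X$ is a fibre bundle $P\to B$ with structure group $\Ham(X,\omega)$. Unless we say otherwise, $B$ is a connected finite CW complex. Its \emph{Brauer group} $\Br(B)$ is the torsion subgroup of $H^3(B;\bZ)$.

\begin{Theorem}\label{thm:main}
The following conditions on $B$ are equivalent.
\begin{enumerate}
\item $\Br(B)=0$.
\item For every Hamiltonian fibration $P\to B$ with closed fibre $X$, the restriction $K^*(P)\to K^*(X)$ is a split surjection, and $K^*(P)\cong K^*(B\times X)$ as $K^*(B)$-modules.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{cor:projective}
Let $P\to B$ be a smooth morphism of smooth complex projective varieties with connected fibre $X$. If $B$ is simply connected and $H^3(B;\bZ)$ is torsion-free, then the topological $K$-groups satisfy $K^*(P)\cong K^*(B\times X)$.
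\end{Corollary}

The implication (2)$\Rightarrow$(1) is classical, and is recalled in Example \ref{ex:brauer}. The converse is the case $N=1$ of a statement about spectra which holds over every base.

\begin{Theorem}\label{thm:general}
Let $N$ be the order of $\Br(B)$, and let $\bE=KU[1/N]$. For every Hamiltonian fibration $P\to B$ with closed fibre $X$, the map $\bE\wedge X_+\to\bE\wedge P_+$ has a left inverse as a map of $\bE$-modules. There is an equivalence of $\bE$-modules
\[
\bE\wedge P_+\simeq \bE\wedge (B\times X)_+
\]
which induces an isomorphism of $\bE^*(B)$-modules on $\bE$-cohomology.
\end{Theorem}

No prime dividing $N$ can be left uninverted. Nor can $KU$ be replaced by $H\bZ$, by connective $K$-theory, or by $MU$. Section \ref{sec:examples} gives the examples. The hypothesis can also be moved from the base to the fibre.

\begin{Corollary}\label{cor:fibre}
If $\pi_1\Ham(X,\omega)$ is torsion-free, then every Hamiltonian fibration with fibre $X$, over any finite complex, satisfies the conclusion of Theorem \ref{thm:main}(2). For arbitrary $X$, so does every fibration whose structure group lifts to the universal cover of $\Ham(X,\omega)$.
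\end{Corollary}

The content of Theorem \ref{thm:general} is chiefly at the torsion primes of $B$. On tensoring with $\bQ$ it gives the statement conjectured by Lalonde and McDuff \cite{LM}.

\begin{Corollary}\label{cor:rational}
For a Hamiltonian fibration with closed fibre over any connected CW complex, $H^*(P;\bQ)\to H^*(X;\bQ)$ is surjective.
\end{Corollary}

Rational splitting goes back to Deligne \cite{De} for projective families and to Kirwan \cite{Ki} for compact structure groups. For Hamiltonian fibrations over $S^2$ it is due to Lalonde, McDuff and Polterovich \cite{LMP,Mc}, who used the Seidel representation \cite{Se}. It was extended in \cite{LM} to bases such as three-dimensional complexes and products of projective spaces. Abouzaid, McLean and Smith \cite{AMS} proved that splitting over $S^2$ holds in every complex-oriented theory; see also \cite{BX,AB}. Bai and Pomerleano \cite{BP} carried this to products of Grassmannians. Bai, Pomerleano and Xu \cite{BPX} treated stably rational varieties, and certain other rationally connected bases, with coefficients in a field. They asked about complex-oriented theories in the stably rational case. Such varieties have torsion-free $H^3$, so Theorem \ref{thm:main} answers that question for $K$-theory.

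The results just cited for bases of higher dimension and general structure group rely on rational curves in the base. Our spheres are merely continuous, and are produced by homotopy theory. There are precedents for the special behaviour of $K$-theory when the structure group is finite-dimensional. Harada and Landweber \cite{HL} proved a form of $K$-theoretic equivariant formality for Hamiltonian actions of compact connected groups with torsion-free fundamental group, and Panin \cite{Pa} computed the algebraic $K$-theory of twisted flag varieties in terms of Brauer classes.

\begin{Remark}
The main homotopy-theoretic step, Theorem \ref{thm:almost}, is a mod $p$ $K$-theory relative of Goodwillie's theorem \cite{Go} that the periodic rational equivariant homology of a free loop space depends only on the fundamental group. It is phrased in the language of almost mathematics \cite{GR}. Two other ideas that we borrow are that nodal degenerations trivialise the rotation action (compare \cite{DC}), and the Euler class argument of Atiyah and Bott \cite{AtB}. All the analysis that we need is quoted from \cite{AMS}, as Theorem \ref{thm:AMS}.
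\end{Remark}

\noindent\textbf{Organisation of the paper.} Section \ref{sec:examples} contains examples. Section \ref{sec:outline} states one symplectic and one topological result, and derives everything above from them. The symplectic result is proved in Sections \ref{sec:chains} and \ref{sec:discs}. The topological result is proved in Sections \ref{sec:loops} and \ref{sec:torus}, which use no symplectic geometry.

\section{Examples and counterexamples}\label{sec:examples}

\begin{Example}\label{ex:brauer}
Let $\alpha\in\Br(B)$ have prime order $p$. By a theorem of Serre \cite[Th\'eor\`eme 1.6]{Gr}, $\alpha$ is the obstruction class of a $PU(n)$-bundle. The associated $\bC\bP^{n-1}$-bundle $P\to B$ is Hamiltonian, and in its Serre spectral sequence the hyperplane class transgresses to $\pm\alpha$. Suppose that $c\cdot[\mathcal{O}(1)]$ extends to $K^0(P)$. Taking first Chern classes shows that $c\alpha=0$, so $p$ divides $c$. Hence restriction to the fibre is not surjective, even after localising at $p$. This proves (2)$\Rightarrow$(1) in Theorem \ref{thm:main}.
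\end{Example}

\begin{Example}\label{ex:G2}
Let $X=G_2/T$ be the flag manifold, and let $P\to B$ be the restriction of $BT\to BG_2$ to a finite skeleton of large dimension. The base is $3$-connected, so Theorem \ref{thm:main} applies. Since $H^*(G_2;\bZ)$ has $2$-torsion, $H^*(X;\bZ)$ is not generated in degree two \cite{Bo}, and so $H^*(P;\bZ)\to H^*(X;\bZ)$ is not onto. As $X$ has only even cells, both $MU^*(X)$ and $ku^*(X)$ surject onto $H^*(X;\bZ)$. Restriction therefore fails to be surjective in these theories too.
\end{Example}

\begin{Example}
Let a finite group $\Gamma$ act on $X$ by Hamiltonian diffeomorphisms, and let $B$ be a finite skeleton of $B\Gamma$ of dimension at least four. Then $\Br(B)$ is the Schur multiplier of $\Gamma$. Thus the Borel construction over $B$ splits in $K$-theory when $\Gamma$ is cyclic or generalised quaternion, whether or not the action extends to a connected compact group.
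\end{Example}

\section{The proof in outline}\label{sec:outline}

\subsection{Coefficients}

Fix a prime $p$ and an integer $k\geq1$, and set $\bK=KU/p^k$. This is a $KU$-module annihilated by $p^k$. It has a product making it a $K(1)$-local complex-oriented ring spectrum \cite{St}. We write $H_*(-;\bK)$ and $H^*(-;\bK)$ for the associated $\bZ/2$-graded theories.

Let $q\in K^0(BS^1)$ be the class of the standard character, and put $u=q-1$. If $Z$ is a space over $BS^1$, then $u$ acts on $H_*(Z;\bK)$ by cap product, and each class is killed by a power of $u$. So $H_*(Z;\bK)$ is a module over $(\bZ/p^k)[[u]]$. Up to a unit, the Euler class of the character of weight $j$ is $q^j-1$. For any space $Z$,
\begin{equation}\label{eqn:beta}
H_*(Z\times BS^1;\bK)=\bigoplus_{n\geq0}H_*(Z;\bK)\,\beta_n,\qquad u\beta_n=\beta_{n-1},\quad u\beta_0=0 .
\end{equation}
We denote the $p$-adic valuation by $v$.

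\begin{Lemma}\label{lem:euler}
Let $j\neq 0$ and $s\geq k$.
\begin{enumerate}
\item Modulo $p$, the series $q^j-1$ is a unit times $u^{p^{v(j)}}$.
\item Modulo $p^k$, the series $q^j-1$ divides a power of $u$.
\item Modulo $p^k$, the series $q^{p^s}-1$ is divisible by $u^{p^{s-k+1}}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $q^{p^i}\equiv 1+u^{p^i}$ modulo $p$. This gives (1), and (2) follows since $p$ is nilpotent. For (3), take $i=s-k+1$ and raise the congruence to the power $p^{k-1}$, which makes it valid modulo $p^k$.
\end{proof}

\subsection{Extending a fibration over the loop space}

Let $LB$ be the free loop space, with the rotation action of $S^1$, and let $\Lambda B=(LB)_{hS^1}$ be its Borel construction. The constant loops give a map $B\times BS^1\to\Lambda B$. Fix a base point $b_0\in B$, which we also view as a constant loop, and let $X$ be the fibre over it.

\begin{Definition}
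A \emph{loop extension} of a fibration $P\to B$ is a space $\cP\to\Lambda B$, together with a map $P\times BS^1\to\cP$ covering $B\times BS^1\to\Lambda B$.
\end{Definition}

Given a loop extension, a pair $(A,A')$ of $S^1$-spaces, and an equivariant map $A\to LB$, we set
\begin{equation}\label{eqn:h}
h(A,A')=H_*\big(A_{hS^1}\times_{\Lambda B}\cP,\ A'_{hS^1}\times_{\Lambda B}\cP;\ \bK\big),
\end{equation}
where the fibre products are homotopy fibre products. This is a homology theory on $S^1$-spaces over $LB$. It has an action of $u$, and Thom isomorphisms for complex representations. The loop extension gives a map
\begin{equation}
\jmath: H_*(X;\bK)\longrightarrow H_*(X\times BS^1;\bK)\longrightarrow h(b_0),
\end{equation}
whose first arrow is $m\mapsto m\beta_0$. We call the extension \emph{divisible} if $u$ acts surjectively on $h(b_0)$.

\begin{Proposition}\label{prop:symplectic}
Every Hamiltonian fibration with closed fibre has a divisible loop extension for which $\jmath$ is injective.
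\end{Proposition}

\begin{Theorem}\label{thm:topological}
Suppose that $B$ is simply connected and $H_2(B;\bZ)$ is torsion-free. If a fibration $P\to B$ has a divisible loop extension, then the kernel of $H_*(X;\bK)\to H_*(P;\bK)$ is contained in the kernel of $\jmath$.
\end{Theorem}

Informally, $\cP$ plays the part of the family of Hamiltonian Floer complexes over $LB$. We build it from spaces of continuous maps, so no Floer theory is needed.

\subsection{Deduction of the main results}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $p$ be a prime not dividing $N$. We claim that $H_*(X;\bK)\to H_*(P;\bK)$ is injective for every $k$.

Since $\Ham(X,\omega)$ is connected, $P$ is pulled back from the quotient of $B$ by its $1$-skeleton, and it suffices to prove the claim there. This quotient is simply connected. The torsion subgroup $\mu$ of its second homology is that of $H_2(B;\bZ)$, and has order $N$. So we may assume that $B$ is simply connected.

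Choose a map $B\to K(\mu,2)$ inducing a projection $\pi_2(B)\to\mu$, and let $\widetilde B$ be its homotopy fibre. Then $\widetilde B$ is simply connected, of finite type, and has free $\pi_2$. The fibre $K(\mu,1)$ of $\widetilde B\to B$ is $\bZ/p$-acyclic, so the pullback $\widetilde P\to P$ is an isomorphism on $\bK$-homology. A class which dies in $P$ therefore dies over some finite skeleton of $\widetilde B$, of dimension at least three. Proposition \ref{prop:symplectic} and Theorem \ref{thm:topological}, applied to that skeleton, show that the class is zero. This proves the claim.

The group $K_*(X)/p^k$ embeds naturally in $H_*(X;\bK)$. So the map $\bE_*(X)\to\bE_*(P)$ of finitely generated $\bZ[1/N]$-modules is injective modulo every prime power. It is therefore injective with pure image, and hence split injective. The ring $\bE_*$ has graded global dimension one, so by the universal coefficient theorem a left inverse is induced by a map of $\bE$-modules $r:\bE\wedge P_+\to\bE\wedge X_+$. The restriction of $r$ to $\bE\wedge X_+$ is an equivalence, and after composing with its inverse we may take it to be the identity.

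Now use the map $P\to B\times P$ to form
\[
\bE\wedge P_+\longrightarrow B_+\wedge\bE\wedge P_+\xrightarrow{\ 1\wedge r\ }B_+\wedge\bE\wedge X_+ .
\]
Since $B$ is connected, $r$ restricts to an equivalence on every fibre. Induction over the cells of $B$ shows that the composite is an equivalence. It is compatible with the diagonal of $B$, so it is $\bE^*(B)$-linear on cohomology.
\end{proof}

Together with Example \ref{ex:brauer}, this proves Theorem \ref{thm:main}.

\begin{proof}[Proofs of the Corollaries]
In Corollary \ref{cor:projective}, a K\"ahler form on $P$ makes $P\to B$ a symplectic fibration, which is Hamiltonian by \cite[Theorem 1.1]{LM}.

For Corollary \ref{cor:fibre}, collapse the $1$-skeleton of $B$. Then attach finitely many $3$-cells to kill the kernel of $\pi_2(B)\to\pi_1\Ham(X,\omega)$. The fibration extends over the new complex, whose $\pi_2$ is torsion-free. If the structure group lifts to the universal cover, the same construction kills all of $\pi_2$. In either case the new complex has trivial Brauer group, and the left inverse $r$ pulls back to $P$.

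For Corollary \ref{cor:rational}, the Chern character shows that $H_*(X;\bQ)\to H_*(P;\bQ)$ is injective over every connected finite subcomplex containing $b_0$. It is therefore injective over the whole base.
\end{proof}

\section{Chains of spheres}\label{sec:chains}

\subsection{The universal chain}

We use the standard family of expanded degenerations \cite{Li}. Write points of $\bC\bP^1$ as $z_i=x_i/y_i$. For $t\in\bC^n$, let
\begin{equation}
C_t=\{(z_0,\ldots,z_n)\in(\bC\bP^1)^{n+1}\ :\ x_iy_{i-1}=t_i\,x_{i-1}y_i\ \text{ for } 1\leq i\leq n\}.
\end{equation}
It has two marked points, $\sigma_0=(0,\ldots,0)$ and $\sigma_\infty=(\infty,\ldots,\infty)$. Forgetting the last coordinate gives a map
\begin{equation}\label{eqn:forget}
\mathrm{pr}:C_{(t,\tau)}\to C_t .
\end{equation}
This is an isomorphism if $\tau\neq0$. If $\tau=0$, it contracts a sphere attached at $\sigma_\infty$. So $C_t$ is a chain of spheres with one node for each vanishing $t_i$. The total space of the family is smooth, since each step blows up a smooth centre. The function $z_n$ identifies $\{z_n\neq0\}\subset C_t$ with $\bC\bP^1\setminus\{0\}$.

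The torus $T^{n+1}$ acts on the family by $z_i\mapsto\theta_iz_i$ and $t_i\mapsto\theta_i\theta_{i-1}^{-1}t_i$. Taking Borel constructions, with $ET^{n+1}=(S^\infty)^{n+1}$, gives a family of chains over $\cB_n=(\bC^n)_{hT^{n+1}}$. The action extends to $(\bC^*)^{n+1}$. So each finite-dimensional stage of this family is a proper holomorphic map $\cC\to\cB$ of smooth quasi-projective varieties.

The aim of this section is a parametrised form of the splitting theorem of \cite{AMS}.

\begin{Proposition}\label{prop:chains}
Let $Z$ be a connected finite complex with base point $*$. Let $C_Z\to Z$ be the family of chains pulled back under a map $Z\to\cB_n$, and let $f:C_Z\to B$ be continuous. Assume that
\begin{enumerate}
\item $f\circ\sigma_\infty$ is the constant map to $b_0$;
\item the curve $C_*$ over the base point is smooth, and $f$ is constant on it.
\end{enumerate}
Then, for any Hamiltonian fibration $P\to B$ with closed fibre $X$, the inclusion of the fibre over $*$ induces an injection
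\[
H_*(X;\bK)\to H_*\big((f\circ\sigma_0)^*P;\bK\big).
\]
\end{Proposition}

\subsection{Virtual classes}

A smooth global Kuranishi chart for a compact space $\cM$ consists of a compact Lie group $G$, a smooth $G$-manifold $\cT$ with finite stabilisers, an equivariant vector bundle over $\cT$, and an equivariant section $\mathfrak{s}$ with $\mathfrak{s}^{-1}(0)/G\cong\cM$. It is \emph{regular and free} along a subset of $\cM$ if, along that subset, $\mathfrak s$ is smooth and transverse to zero and $G$ acts freely. The following is proved in \cite[Sections 5.7, 5.8 and 6]{AMS} for every $K(n)$-local complex-oriented ring spectrum. See also \cite[Section 2.1]{HS} for the construction with tame almost complex structures.

\begin{Theorem}[Abouzaid--McLean--Smith]\label{thm:AMS}
Let $M$ be a closed symplectic manifold, $J$ a tame almost complex structure, and $\beta\in H_2(M;\bZ)$.
\begin{enumerate}
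\item The space $\overline{\cM}_{0,2}(M,J,\beta)$ of stable maps has a smooth $\bK$-oriented global Kuranishi chart in which evaluation extends to an invariant smooth submersion $\ev:\cT\to M\times M$. The chart can be taken regular and free along any given closed set of regular maps without automorphisms, inducing the usual smooth structure there.
\item Let $\cM$ be a compact space with a smooth $\bK$-oriented global Kuranishi chart. A map $g$ from $\cM$ to a closed $\bK$-oriented manifold $Y$ has a pushforward $g_*:H^*(\cM;\bK)\to H^*(Y;\bK)$. If the chart is regular and free, this is the usual Gysin map.
\item Suppose that $g$ extends to an invariant smooth submersion $\cT\to Y$, and let $Y'\subset Y$ be a closed $\bK$-oriented submanifold. Then $(g_*\alpha)|_{Y'}$ is the pushforward of $\alpha|_{g^{-1}(Y')}$ for the chart obtained by restricting to the preimage of $Y'$ in $\cT$.
\end{enumerate}
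\end{Theorem}

Our total spaces will not be closed. The next lemma allows us to apply Theorem \ref{thm:AMS} as it stands.

\begin{Lemma}\label{lem:close}
Let $(\overline Q,\Omega)$ be a compact symplectic manifold with boundary, with $[\Omega]$ integral. Let $Q'$ be a relatively compact open subset of its interior. For some $j$ and some small ball $D\subset\bC^j$, the product $Q'\times D$ is symplectomorphic to an open subset of a closed symplectic manifold $M$.
\end{Lemma}

\begin{proof}
Let $M_0$ be the product of a large Grassmannian and a large projective space, with the standard integral K\"ahler form $\omega_0$. Let $\mathcal V$ be the tautological bundle of the Grassmannian. Choose a map $g:\overline Q\to M_0$ whose first component classifies $T\overline Q$, and whose second component is such that $g^*[\omega_0]=[\Omega]$. Choose a complex bundle $\mathcal W$ on $M_0$ with $TM_0\oplus\mathcal W\cong\mathcal V\oplus\bC^j$, where $j$ is large.

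Let $M=\bP(\bC\oplus\mathcal W)$. It has a symplectic form, obtained by adding a small multiple of a coupling form to $\omega_0$, which restricts to $\omega_0$ on the section $\bP(\bC)\cong M_0$. The symplectic normal bundle of that section is $\mathcal W$. Viewed as a map to $M$, then, $g$ pulls back the symplectic class to $[\Omega]$, and pulls back $TM$ to $T\overline Q\oplus\bC^j$.

For large $j$, the map $g$ is homotopic to an embedding, and any two real monomorphisms $T\overline Q\to g^*TM$ are homotopic. Gromov's $h$-principle for isosymplectic embeddings \cite[Theorem 12.1.1]{EM} gives a symplectic embedding of the interior of $\overline Q$ homotopic to $g$. Its normal bundle is stably trivial and of large rank, hence trivial. The symplectic neighbourhood theorem completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:chains}}

\emph{Step 1: thickening the parameter space.} The map $Z\to\cB_n$ lands in a finite stage $\cB$. Choose an embedding of $Z$ in some $\bC^l$, and use the graph to regard $Z$ as a subset of $\cB\times\bC^l$. The complex $B$ is an absolute neighbourhood retract and $\cC\to\cB$ is proper. So $f$ extends to the family $\cC_U$ over an open neighbourhood $U$ of $Z$, still with $f\circ\sigma_\infty=b_0$.

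Choose a proper smooth function $\varphi:U\to[0,\infty)$ which vanishes on $Z$ and has $1$ as a regular value. Then $\overline Z=\{\varphi+|w|^2=1\}\subset U\times\bC$ is a closed, stably complex manifold containing $Z\times\{1\}$. From now on $U$ denotes a tubular neighbourhood of $\overline Z$ in this product, with the family and the map $f$ pulled back to it. It is a complex manifold.

Let $Q\to\cC_U$ be a smooth Hamiltonian fibration isomorphic to $f^*P$. Let $Q_0$ and $Q_\infty$ be its restrictions to $\sigma_0(\overline Z)$ and $\sigma_\infty(\overline Z)$. These are closed stably complex manifolds. By assumption (1) there is a map $\kappa:Q_\infty\to X$ which is a homeomorphism on each fibre.

Since $\bZ/p^k$ is self-injective, $H^*(-;\bK)\cong\mathrm{Hom}(H_*(-;\bK),\bZ/p^k)$ on finite complexes. It therefore suffices to show that restriction to the fibre over $*$,
\begin{equation}\label{eqn:goal}
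H^*(Q_0;\bK)\to H^*(X;\bK),
\end{equation}
is surjective.

\smallskip
\emph{Step 2: the almost complex structure.} By assumption (2), over a neighbourhood $U_*$ of $*$ we may identify $Q$ with $X\times\bC\bP^1\times U_*$, in such a way that $\sigma_0$ and $\sigma_\infty$ become $0$ and $\infty$. Choose a Hamiltonian connection on $Q$ and a fibrewise compatible almost complex structure, both products near the curve $C_*$. Lifting the complex structure of $\cC_U$ horizontally gives an almost complex structure $J$ on $Q$, for which $Q\to U$ is holomorphic.

Let $\overline Q\subset Q$ be a compact submanifold of codimension zero whose interior contains $Q|_{\overline Z}$. The coupling form plus a large multiple of a K\"ahler form on $\cC_U$ tames $J$ on $\overline Q$; see \cite[Chapter 6]{MS} for coupling forms. After perturbing and rescaling we obtain a taming form $\Omega$ with integral class. Shrinking $U$, Lemma \ref{lem:close} realises $Q\times D$ as an open subset of a closed symplectic manifold $M$. Shrinking $U$ and $D$ again, we extend $J\times i$ to a tame almost complex structure on $M$, still denoted $J$.

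\smallskip
\emph{Step 3: the moduli space.} Let $\beta\in H_2(M;\bZ)$ be the class of a sphere $\{x\}\times C_*\times\{0\}$. Consider the locally closed, stably complex submanifolds
\[
S_1=Q|_{\sigma_0(U)}\times D,\qquad S_2=Q_\infty\times\{0\}
\]
of $M$. Let $\cM\subset\overline{\cM}_{0,2}(M,J,\beta)$ consist of the stable maps which evaluate into $S_1\times S_2$ and whose image lies in a single fibre of $Q\times D\to U\times D$. That fibre necessarily lies over $\overline Z\times\{0\}$, so $\cM$ is compact. It is also open in $\ev^{-1}(S_1\times S_2)$. Indeed, a nearby stable map projects holomorphically into a small coordinate ball of $U\times D$, so its projection is constant.

Take the chart of Theorem \ref{thm:AMS}(1). The preimage of $S_1\times S_2$ in its thickening is a submanifold. A suitable invariant open subset $\cT'$ of this preimage is the thickening of a smooth $\bK$-oriented chart for $\cM$. Lift the tubular retraction $U\to\overline Z$ to a bundle map, to obtain a submersion $\varrho:S_1\to Q_0$. The first evaluation map $\cM\to Q_0$ then extends to the submersion $\varrho\circ\ev_1:\cT'\to Q_0$. Define
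\[
\Psi:H^*(X;\bK)\to H^*(Q_0;\bK),\qquad \Psi(\alpha)=(\ev_1)_*\,\ev_2^*\,\kappa^*\alpha .
\]

\smallskip
\emph{Step 4: restricting to the fibre.} Consider an element of $\cM$ lying over $*$. It is a stable map to $X\times\bC\bP^1$, holomorphic for a product structure. It meets both $X\times\{0\}$ and $X\times\{\infty\}$, so it has degree at least one over $\bC\bP^1$. Its $\Omega$-area is that of $\{x\}\times\bC\bP^1$. Since $\Omega$ tames $J$, the degree is one and the projection to $X$ is constant. Thus the elements of $\cM$ over $*$ are exactly the spheres $\{x\}\times\bC\bP^1$, marked at $0$ and $\infty$.

These spheres have no automorphisms. They are regular in $M$, because $J$ is a product near them and their normal bundles are trivial. Near them, $\overline{\cM}_{0,2}(M,J,\beta)$ is an open subset of $X\times U_*\times D\times(\bC\bP^1)^2$, where the last factor records the marked points. We choose the chart in Step 3 to be regular and free on a neighbourhood of them.

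The fibre of the tubular retraction over $*$ is transverse to $\overline Z$. It follows that the evaluation map on this manifold of spheres is transverse to $\varrho^{-1}(X)\times S_2$, with preimage $X$. So the restriction of the chart $\cT'$ to the preimage of $X\subset Q_0$ is a regular and free chart for $X$, and both evaluation maps are the identity on it. By parts (2) and (3) of Theorem \ref{thm:AMS}, the map $\alpha\mapsto\Psi(\alpha)|_X$ is pullback by a homeomorphism of $X$, followed by the Gysin map of the identity for some pair of $\bK$-orientations. It is therefore bijective, and \eqref{eqn:goal} is surjective. \qed

\section{Spaces of nodal discs}\label{sec:discs}

This section proves Proposition \ref{prop:symplectic}.

\subsection{Construction}

For $t\in\bC^n$ let $\Sigma_t=\{|z_n|\leq1\}\subset C_t$. This is a disc with a chain of spheres attached, and it contains $\sigma_0$. We parametrise its boundary by $z_n^{-1}$. Let $\cD_n$ be the space of triples
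\[
(t,f,x),\qquad t\in\bC^n,\quad f:\Sigma_t\to B\ \text{continuous},\quad x\in P_{f(\sigma_0)} .
\]
We measure distances between the maps $f$ by the Hausdorff distance between their graphs. A map from a compact space to $\cD_n$ is then the same as a continuous family of such triples.

Restricting $f$ to the boundary gives a map $\cD_n\to LB$. It is a fibration, because the collar $\{1/2\leq|z_n|\leq1\}$ is independent of $t$. It is equivariant for the last projection $T^{n+1}\to S^1$, so it induces a map
\[
\cP_n:=(\cD_n)_{hT^{n+1}}\longrightarrow\Lambda B .
\]
We write points of $\cP_n$ as $[t,f,x;v_0,\ldots,v_n]$, with $v_i\in S^\infty$. Since \eqref{eqn:forget} identifies $\Sigma_{(t,1)}$ with $\Sigma_t$, there are maps over $\Lambda B$
\begin{equation}\label{eqn:stabilise}
\begin{gathered}
\cP_n\to\cP_{n+1},\\
[t,f,x;v_0,\ldots,v_n]\mapsto[(t,1),f,x;v_0,\ldots,v_n,v_n].
\end{gathered}
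\end{equation}
Let $\cP$ be their mapping telescope. The constant discs give a map $P\times BS^1\to\cP_0$, which makes $\cP$ a loop extension of $P$.

Let $\cP_n^0\subset\cP_n$ be the subspace on which $f$ sends $\partial\Sigma_t$ to $b_0$. Since $\cD_n\to LB$ is a fibration,
\begin{equation}
h(b_0)=\varinjlim_n H_*(\cP_n^0;\bK).
\end{equation}
For a point of $\cP^0_n$, we write $\bar f:C_t\to B$ for the extension of $f$ by the constant $b_0$.

\subsection{Divisibility}

\begin{Lemma}
The loop extension $\cP$ is divisible.
\end{Lemma}

\begin{proof}
For $\tau\in[0,1]$, the map \eqref{eqn:forget} sends the boundary of $\Sigma_{(t,\tau)}$ into $\{|z_n|\geq1\}$, where $\bar f=b_0$. Hence
\[
[t,f,x;v_0,\ldots,v_n]\mapsto[(t,\tau),\bar f\circ\mathrm{pr},x;v_0,\ldots,v_n,v_n]
\]
is a homotopy of maps $\cP_n^0\to\cP_{n+1}^0$. At $\tau=1$ it is the map \eqref{eqn:stabilise}.

The last circle in $T^{n+2}$ fixes the triple $((t,0),\bar f\circ\mathrm{pr},x)$, since it only rotates the component contracted by $\mathrm{pr}$. At $\tau=0$ we may therefore let the last entry $v_{n+1}$ vary independently. This factors our map as
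\[
\cP_n^0\longrightarrow\cP_n^0\times BS^1\longrightarrow\cP_{n+1}^0 ,
\]
where the second arrow pulls $u$ back to the class $u$ on the factor $BS^1$. By \eqref{eqn:beta}, this class acts surjectively on $H_*(\cP_n^0\times BS^1;\bK)$. So the image of every class from $\cP_n^0$ is divisible by $u$ in $H_*(\cP_{n+1}^0;\bK)$.
\end{proof}

\subsection{Injectivity}

\begin{Lemma}
If $P$ is Hamiltonian with closed fibre, then $\jmath$ is injective.
\end{Lemma}

\begin{proof}
Forgetting $x$ exhibits $\cP_n^0$ as an $X$-bundle over a space $\mathcal Z_n$, pulled back from $P$ by evaluation at $\sigma_0$. The map $\jmath$ is induced by including the fibre over a point $*$ at which $t=(1,\ldots,1)$ and $f$ is constant.

A class in the kernel of $\jmath$ dies in some $\cP_n^0$. It therefore dies over some connected finite complex $Z$ with a based map to $\mathcal Z_n$. Such a map gives a map $Z\to\cB_n$ and a continuous map $\bar f:C_Z\to B$. These satisfy the hypotheses of Proposition \ref{prop:chains}, so the class is zero.
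\end{proof}

\section{Free loop spaces and iterated covers}\label{sec:loops}

In this section $\cP\to\Lambda B$ is an arbitrary map, and $h$ is defined by \eqref{eqn:h}.

\subsection{Solenoidal loops}

Let $\bT$ be the inverse limit of the $p$-th power maps of $S^1$. It has projections $\pi_s:\bT\to S^1$ for $s\geq0$, with $\pi_s=\pi_{s+1}^p$. Its characters are the $\pi_t^j$. For a space $Y$, let $L_sY\cong LY$ be the space of maps $\bT\to Y$ which factor through $\pi_s$, and set
\[
L_\infty Y=\varinjlim_s L_sY .
\]
The inclusion $L_sY\subset L_{s+1}Y$ sends a loop to its $p$-fold cover. The group $\bT$ acts on $L_\infty Y$ by $(g\gamma)(x)=\gamma(xg)$, and $L_sY$ is the fixed set of $\ker\pi_s$.

Call a subgroup of $\bT$ \emph{admissible} if it is the kernel of a non-trivial character. A \emph{$\bT$-complex} is a space built by attaching cells $\bT/H\times D^n$ with $H$ admissible; we call $n$ the dimension of the cell. In particular a $\bT$-complex has no fixed points. If $A$ is a finite $\bT$-complex and $V$ is a unitary representation, then $A\times S(V)$ and $A\times D(V)$ are finite $\bT$-complexes, by equivariant triangulation \cite{Il}. So is $S(V)$, if $V$ has no trivial summand.

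Let $(A,A')$ be a pair of finite $\bT$-complexes, with an equivariant map $A\to L_\infty B$. For all large $s$ the action factors through $\pi_s$, and the map lands in $L_sB\cong LB$. We write $h^{(s)}(A,A')$ for the resulting group \eqref{eqn:h}, and define
\begin{equation}
\hh(A,A')=\prod_{s\gg0}h^{(s)}(A,A')\Big/\bigoplus_{s\gg0}h^{(s)}(A,A').
\end{equation}

Any pair $(Z,Z')$ of $\bT$-spaces over $L_\infty B$ receives a map from a pair of $\bT$-complexes which is a weak equivalence on the fixed sets of all admissible subgroups. We define $\hh(Z,Z')$ to be the colimit of $\hh$ over the finite subpairs of such an approximation. This is the usual extension of a homology theory from finite complexes. Products and filtered colimits are exact, so $\hh$ is homotopy invariant, has long exact sequences, and satisfies excision for attachments along equivariant cofibrations. Every class comes from a finite pair, and a class which vanishes does so in a larger finite pair.

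The Thom isomorphisms for $h^{(s)}$ give Thom isomorphisms for $\hh$. Hence, for each representation $V$, there is an exact Gysin sequence
\begin{equation}\label{eqn:gysin}
\cdots\to\hh(Z\times S(V),Z'\times S(V))\to\hh(Z,Z')\xrightarrow{\,e(V)\,}\hh(Z,Z')\to\cdots
\end{equation}
in which $e(V)$ acts on the $s$-th factor as the Euler class of $V$.

For a non-negative $\rho\in\bZ[1/p]$, let $U^\rho$ be the operator on $\hh$ which acts as $u^{\rho p^s}$ on the $s$-th factor.

\begin{Definition}
A class is \emph{almost zero} if it is killed by $U^\epsilon$ for every $\epsilon>0$ in $\bZ[1/p]$. A group is almost zero if all its elements are.
\end{Definition}

Almost zero groups are closed under subgroups, quotients and extensions.

\begin{Theorem}\label{thm:almost}
Let $Y$ be a $2$-connected space of CW type, with base point $y_0$ and a map to $B$. Then $\hh(L_\infty Y,y_0)$ is almost zero.
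\end{Theorem}

\subsection{The cyclic bar filtration}

We write $C_r\subset S^1$ for the subgroup of order $r$.

\begin{Lemma}\label{lem:filtration}
For $Y$ as in Theorem \ref{thm:almost}, there are $S^1$-spaces $F_0\subset F_1\subset\cdots$, with $F_0$ a point, and compatible based equivariant maps $F_m\to LY$, such that:
\begin{enumerate}
\item $F_j$ is obtained from $F_{j-1}$ by attaching a cofibration of the form $S^1\times_{C_j}N_j'\subset S^1\times_{C_j}N_j$;
\item for every $r\geq1$, the map $F_m^{C_r}\to(LY)^{C_r}$ is $(3\lfloor m/r\rfloor+1)$-connected.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose a simplicial model of $Y$ with a single simplex in each dimension at most two, and let $G$ be the realisation of its Kan loop group. Then $BG\simeq Y$, and every cell of $G$ other than the identity has dimension at least two. Let $F$ be the cyclic bar construction of $G$. There is an equivariant map $F\to LBG\simeq LY$ which is a weak equivalence on $C_r$-fixed points for every $r$ \cite[Proposition 2.6]{BHM}.

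A point of $F$ is a finite subset of the circle labelled by non-identity elements of $G$. Let $F_m$ consist of the configurations of at most $m$ points; this is the cyclic $(m-1)$-skeleton. By \cite[Section 2.2]{Ma}, property (1) holds with $N_j=\Delta^{j-1}\times G^j$. The subspace $N_j'$ consists of the points which lie over $\partial\Delta^{j-1}$ or have some entry equal to the identity.

The cells of $N_j$ outside $N_j'$ have dimension at least $(j-1)+2j=3j-1$. Hence $(F,F_m)$ is $(3m+1)$-connected. A configuration fixed by $C_r$ is the preimage of a configuration under the $r$-fold cover of the circle. This identifies $(F^{C_r},F_m^{C_r})$ with $(F,F_{\lfloor m/r\rfloor})$, by the edgewise subdivision homeomorphism of \cite[Section 1]{BHM}. Property (2) follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:almost}}

The cofibre sequences $KU/p\to KU/p^k\to KU/p^{k-1}$ give long exact sequences in $\hh$, so we may assume that $k=1$. For a non-trivial character put $\|\pi_t^j\|=p^{v(j)-t}$, and extend this additively to representations without trivial summands. By Lemma \ref{lem:euler}(1),
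\begin{equation}\label{eqn:norm}
e(V)=\text{unit}\cdot U^{\|V\|}.
\end{equation}

If a $\bT$-space maps equivariantly to $\bT/\ker\chi$, then $\chi$ defines a trivial line bundle on its Borel constructions, and so $e(\chi)$ acts as zero on $\hh$. Applying this to the cells of a finite pair shows that every class in $\hh$ is killed by some $U^\rho$. It therefore suffices to prove the following claim, and to iterate it.

\smallskip
\noindent\emph{Claim. If $a\in\hh(L_\infty Y,y_0)$ is killed by $U^\rho$ with $\rho>0$, then it is killed by $U^{\rho'}$ for some $\rho'\leq0.9\rho$.}
\smallskip

Choose a finite pair $(A,A')\to(L_\infty Y,y_0)$ and a class $a_0\in\hh(A,A')$ mapping to $a$, with $U^\rho a_0=0$. Let $d$ bound the dimensions of the cells of $A$.

\smallskip
\emph{Step 1: choice of constants.} Put $c=1-1/p$ and $b_1=\max(d,100)$. Let $J$ be a large integer. There is a unique integer $t$ for which
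\[
\xi=\frac{\rho\,p^{t-J}}{5(1+cJ)}
\]
lies in $[b_1,pb_1)$. Put $b=\lceil\xi\rceil$, so that $b\leq pb_1$ and
\begin{equation}\label{eqn:tuning}
\rho\ \leq\ 5b\,p^{J-t}(1+cJ)\ \leq\ 1.01\rho .
\end{equation}
As $J\to\infty$ we have $t\to\infty$, while $b$ stays bounded. We may therefore fix $J$ so large that the action on $A$ factors through $\pi_t$, and
\begin{equation}\label{eqn:ratio}
\frac45\cdot\frac{1+cJ+c\log_p(4b)}{1+cJ}\ \leq\ 0.85 .
\end{equation}
We now regard $A$ as an $S^1$-complex via $\chi=\pi_t$, with a map to $L_tY\cong LY$.

\smallskip
\emph{Step 2: lifting the class to a sphere bundle.} Let $V$ be the sum of copies of the characters $\chi,\chi^p,\ldots,\chi^{p^J}$, with multiplicities chosen so that
\[
n_i:=\dim_{\bC}V^{C_{p^i}}=5b\,p^{J-i}\qquad(0\leq i\leq J).
\]
Summation by parts gives
\[
\|V\|=p^{-t}\Big(n_0+\sum_{i=1}^Jn_i(p^i-p^{i-1})\Big)=5b\,p^{J-t}(1+cJ).
\]
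By \eqref{eqn:norm} and \eqref{eqn:tuning}, $e(V)a_0=0$. By \eqref{eqn:gysin}, the class $a_0$ lifts to $\hh(A\times S(V),A'\times S(V))$.

\smallskip
\emph{Step 3: compressing into the filtration.} Let $m=4b\,p^J$. Every isotropy group of $A\times S(V)$ is one of the groups $C_{p^i}$ with $0\leq i\leq J$. A cell with isotropy $C_{p^i}$ lies in $A\times S(V^{C_{p^i}})$, so its dimension is at most
\[
d+2n_i\ \leq\ b+10b\,p^{J-i}\ \leq\ 3m/p^i .
\]
By Lemma \ref{lem:filtration}(2), applied one cell at a time, the composite $A\times S(V)\to A\to LY$ is equivariantly homotopic, relative to $A'\times S(V)$, to a map which factors through $F_m$. Hence $a$ lies in the image of $\hh(F_m,F_0)$, where $\bT$ acts on $F_m$ through $\chi$.

\smallskip
\emph{Step 4: the annihilator of the filtration.} By excision and Lemma \ref{lem:filtration}(1), the group $\hh(F_j,F_{j-1})$ is computed on a pair which maps to $S^1/C_j$. It is therefore killed by $e(\chi^j)$. So $\hh(F_m,F_0)$, and with it $a$, is killed by $U^{\rho'}$, where $\rho'=p^{-t}\sum_{j=1}^mp^{v(j)}$. Now
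\[
\sum_{j=1}^mp^{v(j)}=m+\sum_{i\geq1}\Big\lfloor\frac m{p^i}\Big\rfloor(p^i-p^{i-1})\ \leq\ m(1+c\log_pm).
\]
Using \eqref{eqn:ratio} and \eqref{eqn:tuning}, we conclude that
\[
\rho'\ \leq\ 4b\,p^{J-t}\big(1+cJ+c\log_p(4b)\big)\ \leq\ 0.85\,\|V\|\ \leq\ 0.9\rho .
\]
This proves the claim, and the theorem. \qed

\begin{Remark}
Both hypotheses enter in the comparison between Steps 2 and 4. Since $Y$ is $2$-connected, each layer of the filtration gains three dimensions, whereas an Euler class uses up two. Since we work at chromatic height one, all the subgroups $C_{p^i}$ contribute equally to the two sums, so the largest few, where the dimension of $A$ matters, are negligible. At greater height the largest subgroups dominate and the estimate fails, as Example \ref{ex:G2} would suggest.
\end{Remark}

\section{Splitting over a simply connected base}\label{sec:torus}

We now prove Theorem \ref{thm:topological}. Thus $B$ is simply connected, $\pi_2(B)\cong\bZ^r$, and $\cP$ is a divisible loop extension of $P$. Let $T=(S^1)^r$, and let $Y\to B$ be the principal $T$-bundle whose total space is $2$-connected. Choose $y_0\in Y$ over $b_0$.

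\subsection{Euler classes at the base point}

\begin{Lemma}\label{lem:surjective}
If $V$ has no trivial summand, then $e(V)$ acts surjectively on $\hh(y_0)$.
\end{Lemma}

\begin{proof}
For each large $s$, the Euler class of $V$ at level $s$ divides a power of $u$, by Lemma \ref{lem:euler}(2). By divisibility, it acts surjectively on $h(b_0)$. The Gysin sequence for $h$ then shows that $h^{(s)}(S(V))\to h(b_0)$ is injective. So the composite
\begin{equation}\label{eqn:compare}
\hh(S(V))\longrightarrow\hh(y_0)\longrightarrow\prod_s h(b_0)\Big/\bigoplus_s h(b_0)
\end{equation}
is injective, and hence so is its first arrow. The lemma follows from \eqref{eqn:gysin}.
\end{proof}

\subsection{A toric approximation}

Choose $d$ with $2d\geq\dim B$, and let $E=(S^{2d+1})^r$. The torus $T$ acts on $E$ by scalar multiplication in each factor. We let $\bT$ act on each $S^{2d+1}\subset\bC^{d+1}$ diagonally, through the characters $1,\pi_0,\pi_0^2,\ldots,\pi_0^d$. Set
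\begin{equation}
W=(L_\infty Y\times E)/T .
\end{equation}
Projecting loops to $B$ makes $W$ a $\bT$-space over $L_\infty B$. It is also a bundle over $(\bC\bP^d)^r$ with fibre $L_\infty Y$.

The standard cells of $(\bC\bP^d)^r$ are $\bT$-invariant. List them in order of non-decreasing dimension, numbering from zero, and let $W_n$ be the preimage of the union of the cells numbered $0,\ldots,n$. Then $W_0=L_\infty Y$, and we regard $y_0$ as a fixed point of $W_0$.

\begin{Lemma}\label{lem:cells}
For each $n\geq1$ there is a representation $V_n$ without trivial summands such that, as a $\bT$-space over $L_\infty B$, the space $W_n$ is obtained from $W_{n-1}$ by attaching $D(V_n)\times L_\infty Y$ along $S(V_n)\times L_\infty Y$.
\end{Lemma}

\begin{proof}
The cell of complex dimension $l$ in $\bC\bP^d$ is parametrised by the unit disc in $\bigoplus_{i<l}\pi_0^{i-l}$. Its characteristic map lifts to $S^{2d+1}$ as
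\[
z\mapsto\big(z,\sqrt{1-|z|^2},0,\ldots,0\big).
\]
Taking products, the characteristic map of the $n$-th cell lifts to a map $\sigma:D(V_n)\to E$, where $V_n$ has no trivial summand. It satisfies $g\cdot\sigma(z)=\lambda(g)\,\sigma(gz)$ for a homomorphism $\lambda:\bT\to T$ which factors through $\pi_0$.

For $\gamma\in L_\infty Y$, let $\lambda\gamma$ be the loop $x\mapsto\lambda(x)\gamma(x)$. It has the same projection to $B$ as $\gamma$, and $g(\lambda\gamma)=\lambda(g)\cdot\lambda(g\gamma)$. Hence $(z,\gamma)\mapsto[\lambda\gamma,\sigma(z)]$ is an equivariant map over $L_\infty B$. It trivialises the pullback of $W$ to the cell, as required.
\end{proof}

\begin{Proposition}\label{prop:injective}
The kernel of $\hh(y_0)\to\hh(W)$ is almost zero.
\end{Proposition}

\begin{proof}
By Theorem \ref{thm:almost}, the kernel and cokernel of $\hh(y_0)\to\hh(L_\infty Y)$ are almost zero. In particular the statement holds with $W_0$ in place of $W$.

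Let $n\geq1$. Lemma \ref{lem:cells} and the Thom isomorphism identify $\hh(W_n,W_{n-1})$ with $\hh(L_\infty Y)$. Including the point $(0,y_0)$ of $D(V_n)\times L_\infty Y$ gives a composite
\[
\hh(y_0)\longrightarrow\hh(W_n)\longrightarrow\hh(W_n,W_{n-1})\cong\hh(L_\infty Y).
\]
This is multiplication by $e(V_n)$, followed by the natural map $\hh(y_0)\to\hh(L_\infty Y)$. By Lemma \ref{lem:surjective} and Theorem \ref{thm:almost}, its cokernel is almost zero. Therefore so is the cokernel of $\hh(W_n)\to\hh(W_n,W_{n-1})$. By exactness, the kernel of $\hh(W_{n-1})\to\hh(W_n)$ is almost zero. The result follows by induction over the finitely many cells.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:topological}]
The constant loops form a subspace $(Y\times E)/T$ of $W$, on which $H_0=\ker\pi_0$ acts trivially. This subspace is a bundle over $B$ with $2d$-connected fibre $E$, so it has a section $\varsigma$ with $\varsigma(b_0)=y_0$. We obtain an equivariant map from a finite $\bT$-complex,
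\[
\bT/H_0\times B\longrightarrow W,\qquad(g,b)\mapsto g\cdot\varsigma(b).
\]
It sends $\bT/H_0\times\{b_0\}$ to $y_0$, and its composite with $W\to L_\infty B$ sends $(g,b)$ to the constant loop at $b$. At level $s$, the Borel construction of $\bT/H_0$ is $BC_{p^s}$. The loop extension therefore gives compatible maps
\begin{equation}\label{eqn:constant}
\begin{aligned}
H_*(X\times BC_{p^s};\bK)&\to h^{(s)}(\bT/H_0\times\{b_0\}),\\
H_*(P\times BC_{p^s};\bK)&\to h^{(s)}(\bT/H_0\times B).
\end{aligned}
\end{equation}

Suppose that $m\in H_*(X;\bK)$ dies in $P$, and write $m=\partial a$ with $a\in H_*(P,X;\bK)$. For $s\geq k$, put $\nu_s=p^{s-k+1}-1$. By Lemma \ref{lem:euler}(3), the class
\[
a\beta_{\nu_s}\in H_*\big((P,X)\times BS^1;\bK\big)
\]
is killed by $q^{p^s}-1$. By the Gysin sequence, it lifts to a class on $(P,X)\times BC_{p^s}$. Let $m_s\in H_*(X\times BC_{p^s};\bK)$ be the boundary of such a lift. Then $m_s$ maps to $m\beta_{\nu_s}$ in $X\times BS^1$, and it maps to zero in $P\times BC_{p^s}$.

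Through \eqref{eqn:constant}, the sequence $(m_s)$ defines a class in $\hh(y_0)$ which dies in $\hh(W)$. By Proposition \ref{prop:injective}, this class is killed by $U^{\epsilon}$ with $\epsilon=p^{-k}$. Apply the second arrow of \eqref{eqn:compare}. We find that, for all large $s$, the image of $m\beta_{\nu_s}$ in $h(b_0)$ is killed by $u^{p^{s-k}}$. Since $p^{s-k}\leq\nu_s$, it is also killed by $u^{\nu_s}$. But $u^{\nu_s}\cdot m\beta_{\nu_s}=m\beta_0$, whose image is $\jmath(m)$. Hence $\jmath(m)=0$.
\end{proof}

\end{document}
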